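\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}

\title{Rank deficiency of Bernoulli matrices via powers of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of Jain, Sah, and Sawhney that an $n\times n$ matrix $M_n$ with independent $\on{Bernoulli}(p)$ entries, $0<p\le 1/2$, satisfies
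\[\mb{P}[\on{corank}M_n\ge k]=(1-p+o(1))^{kn}.\]
The proof reduces integer kernel vectors modulo powers of two. It applies to all $k=o(\log n)$, and for $k=1$ it is a new proof of Tikhomirov's singularity estimate.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Fix $p\in(0,1/2]$, and let $M_n$ be an $n\times n$ matrix whose entries are independent $\on{Ber}(p)$ variables, equal to $1$ with probability $p$ and to $0$ otherwise. How likely is $M_n$ to be singular? For $p=1/2$, Koml\'os \cite{Kom67} proved that the probability tends to zero, and exponential bounds of increasing strength followed \cite{KKS95,TV07,BVW10}. The correct rate was found by Tikhomirov \cite{Tik20}:
\[\mb{P}[M_n\text{ is singular}]=(1-p+o(1))^n.\]
Precise asymptotics are now known as well, from \cite{JSS21} for $p<1/2$ and from recent work of Hu, Song, and Wu \cite{HSW26} for $p=1/2$.

One can ask the same question about corank at least $k$. A matrix with $k$ zero rows has such a corank, so the probability is at least $(1-p)^{kn}$. Jain, Sah, and Sawhney \cite{JSS22} showed that this gives the correct rate for each fixed $k$, and Song and Wang \cite{SW26} extended their theorem to $k=o(\sqrt{\log n})$. Both proofs work on the Euclidean sphere. They treat compressible vectors by nets and multidimensional small ball estimates, and they treat incompressible vectors by adapting the main argument of \cite{Tik20}, namely random rounding followed by a long analysis of random averages in $\ell_1(\mb{Z})$.

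In this note we prove the theorem from scratch, in a slightly larger range. No result on random matrices and no Littlewood--Offord inequality is assumed.

\begin{theorem}\label{thm:main}
Fix $p\in(0,1/2]$ and $\epsilon>0$. There exist $c>0$ and $n_0$, depending only on $p$ and $\epsilon$, such that for all $n\ge n_0$ and $1\le k\le c\log n$,
\[(1-p)^{kn}\le\mb{P}[\on{corank}M_n\ge k]\le(1-p+\epsilon)^{kn}.\]
\end{theorem}

\begin{remark}
For fixed $k$ this is \cite[Theorem~1.1]{JSS22}, where the displayed equality is to be read as an upper bound. In particular, $n^{-1}\log\mb{P}[\on{corank}M_n\ge k]\to k\log(1-p)$.
\end{remark}

The main idea is to measure size $2$-adically. We take a kernel vector $v$ with integer coordinates, and for a random row $R$ we replace the small ball event $|\langle R,v\rangle|\le 1/N$ by the congruence $\langle R,v\rangle\equiv0\pmod N$, where $N$ is a power of two. Approximating $v$ at scale $1/N$ then means reducing it modulo $N$. This preserves the kernel equations exactly, so nets, rounding, operator norm bounds and tensorization are not needed. The compressible case becomes linear algebra over $\mb{F}_2$. The random averages now live on a finite group, where two elementary lemmas control them. To our knowledge, this use of powers of two as the scales of a threshold argument is new.

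Several ingredients come from earlier work. The outline in Section~\ref{sub:overview} is that of \cite{JSS22}, and the notion of compressibility is modeled on that of Rudelson and Vershynin \cite{RV08}. From Tikhomirov \cite{Tik20} we take the idea of stopping at a threshold scale and counting the vectors at that scale by making them random (``inversion of randomness''). Lemma~\ref{lem:averaging} is a finite group version of his argument of tracing a large value backwards \cite[Section~4]{Tik20}, and he too improves the resulting crude bound by an $\ell_2$ argument. Proposition~\ref{prop:compressible} uses an observation of Odlyzko \cite{Odl88}, and the Fourier estimate in Lemma~\ref{lem:gap} is of a standard kind going back to Hal\'asz \cite{Hal77}. Reduction modulo a prime has often been applied to singularity problems (see e.g.~\cite{TV07,FJLS21,FKS22}), and prime power moduli are standard in the study of cokernels \cite{Woo19}.

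Our method gives no bound on singular values, and it does not recover the precise asymptotics of \cite{JSS21,HSW26}. For much larger $k$, bounds of the form $e^{-ckn}$ with an unspecified constant are due to Rudelson \cite{Rud24} and, for sign matrices and all $k$, to Hunter, Kwan, Sauermann, and Sawhney \cite{HKSS25}.

\subsection{Notation}\label{sub:notation}
Throughout, $q=1-p$, so that $p\le 1/2\le q$, and $b=(b_1,\dots,b_n)$ is a vector of independent $\on{Ber}(p)$ variables. Logarithms are natural. We write $\snorm{\theta}_{\mb{T}}$ for the distance from $\theta$ to the nearest integer. For a function $F$ on $\mb{Z}/N\mb{Z}$, we let $\mb{E}F=N^{-1}\sum_zF(z)$ and
\[\snorm{F}_1=\mb{E}|F|,\qquad\snorm{F}_2=(\mb{E}|F|^2)^{1/2},\qquad\snorm{F}_\infty=\max_z|F(z)|.\]
With this normalization, $\snorm{F}_1\le\snorm{F}_2\le\snorm{F}_\infty$.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{Theorem 1.1}}\label{sec:proof}

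\subsection{Preliminaries}\label{sub:prelims}
Let $\delta\in(0,1/4)$ be a constant, to be chosen in terms of $p$ and $\epsilon$. We always assume that $n$ is sufficiently large in terms of $p$ and $\delta$. Set
\[m=\lfloor\delta n\rfloor,\qquad\mc{N}=\{2^j: j\ge1,\ 2^j\le q^{-(n-4m)}\}.\]
The set $\mc{N}$ is nonempty. Its elements are at most $2^n$, so $|\mc{N}|\le n$.

\begin{definition}\label{def:concentration}
Let $N\in\mc{N}$, and let $v$ be a vector in $\mb{Z}^n$ or in $(\mb{Z}/N\mb{Z})^n$. We call $v$ \emph{incompressible} if at least $m$ of its coordinates are odd, and \emph{compressible} otherwise. We also define
\[\rho_N(v)=\mb{P}_b[\langle b,v\rangle\equiv0\pmod N].\]
\end{definition}

Given $1\le k<n$, let $A$ be the matrix formed by the last $n-k$ rows of $M_n$, and let
\[\Lambda=\{v\in\mb{Z}^n:Av=0\}.\]
Since $A$ has integer entries, $\Lambda$ is a free abelian group of rank at least $k$.

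\subsection{Overview of the proof}\label{sub:overview}
We first deduce the theorem from Propositions~\ref{prop:compressible} and~\ref{prop:structure}, which are stated and proved below.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is the probability that the first $k$ rows vanish. For the upper bound, put $r=q+\epsilon/2$, choose $\delta\in(0,1/4)$ so small that $(e/\delta)^\delta q\le r$ and $q^{1-4\delta}\le r$, and let $c=\delta/100$.

Let $R_1,\dots,R_n$ be the rows of $M_n$. If $\on{corank}M_n\ge k$, then some $n-k$ of them span the row space. By symmetry,
\[\mb{P}[\on{corank}M_n\ge k]\le n^k\,\mb{P}[R_1,\dots,R_k\in\on{span}(R_{k+1},\dots,R_n)].\]
The event on the right makes $R_1,\dots,R_k$ orthogonal to $\Lambda$. Consider the following two events, which depend only on $A$.
\begin{itemize}
\item $\mc{E}_C$: every vector in $\Lambda$ is compressible.
\item $\mc{E}_I$: some incompressible $v\in\Lambda$ has $\mb{P}_b[\langle b,v\rangle=0]>4q^{n-4m}$.
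\end{itemize}
Condition on a value of $A$ for which neither occurs, and fix an incompressible $v\in\Lambda$. The rows $R_1,\dots,R_k$ are independent copies of $b$, so they are all orthogonal to $v$ with probability at most $(4q^{n-4m})^k$. Propositions~\ref{prop:compressible} and~\ref{prop:structure} bound $\mb{P}[\mc{E}_C]$ and $\mb{P}[\mc{E}_I]$, and give
\[\mb{P}[\on{corank}M_n\ge k]\le n^k\Big((e/\delta)^{\delta kn}q^{k(n-k)}+16^{kn}n^{-m/10}+(4q^{n-4m})^k\Big).\]
The first term in the parentheses is at most $2^{k^2}r^{kn}$, and the third is at most $4^kr^{kn}$. Since $m\ge\delta n/2$ and $k\le c\log n$, we have $n^{-m/10}\le e^{-5kn}$, so the second is at most $2^{-kn}\le r^{kn}$. As $2^k\le n$ and $4\le n$, each term is at most $n^kr^{kn}$. The total is therefore at most $(3n^2r^n)^k$, which is at most $(q+\epsilon)^{kn}$ once $n$ is large in terms of $p$ and $\epsilon$.
\end{proof}

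\subsection{Compressible vectors}\label{sub:compressible}
Here it is enough to work modulo $2$.

\begin{proposition}\label{prop:compressible}
For $1\le k<n$, we have $\mb{P}[\mc{E}_C]\le(e/\delta)^{\delta kn}q^{k(n-k)}$.
\end{proposition}

\begin{proof}
A basis of $\Lambda$ stays linearly independent modulo $2$. Indeed, if a nonempty sum of distinct basis vectors were equal to $2w$ with $w\in\mb{Z}^n$, then $w$ would lie in $\Lambda$ and have a coefficient $1/2$ in this basis. Hence, on $\mc{E}_C$, there are linearly independent $u_1,\dots,u_k\in\mb{F}_2^n$, each with at most $\delta n$ nonzero coordinates, such that $Au_1=\dots=Au_k=0$ over $\mb{F}_2$. The number of choices for each $u_i$ is at most
\[\sum_{j\le\delta n}\binom nj\le\delta^{-\delta n}(1+\delta)^n\le(e/\delta)^{\delta n}.\]
For fixed independent $u_1,\dots,u_k$, the equations $\langle b,u_i\rangle=0$ over $\mb{F}_2$ determine some $k$ coordinates of $b$ as functions of the other $n-k$. They therefore hold with probability at most $q^k$. The $n-k$ rows of $A$ are independent, and a union bound finishes the proof.
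\end{proof}

\subsection{Incompressible vectors}\label{sub:incompressible}
It remains to prove the following.

\begin{proposition}\label{prop:structure}
For $1\le k<n$, we have $\mb{P}[\mc{E}_I]\le16^{kn}n^{-m/10}$.
\end{proposition}

The input is a counting estimate, which involves neither $k$ nor the matrix. We prove it in Section~\ref{sub:inversion}.

\begin{proposition}\label{prop:counting}
For each $N\in\mc{N}$, at most $n^{-m/10}N^n$ incompressible vectors $v\in(\mb{Z}/N\mb{Z})^n$ satisfy $\rho_N(v)>2/N$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Suppose that $v\in\Lambda$ witnesses $\mc{E}_I$. The largest element $N_*$ of $\mc{N}$ exceeds $q^{-(n-4m)}/2$, so
\[\rho_{N_*}(v)\ge\mb{P}_b[\langle b,v\rangle=0]>4q^{n-4m}>2/N_*.\]
Let $N$ be the \emph{smallest} element of $\mc{N}$ with $\rho_N(v)>2/N$. Then $N\ne2$, because $\rho_2(v)\le1$. Thus $N/2\in\mc{N}$, and minimality gives
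\begin{equation}\label{eq:threshold}
2/N<\rho_N(v)\le\rho_{N/2}(v)\le4/N.
\end{equation}
The reduction of $v$ modulo $N$ is therefore an incompressible vector $u\in(\mb{Z}/N\mb{Z})^n$ with $2/N<\rho_N(u)\le4/N$ and $Au\equiv0\pmod N$.

For each $N$, Proposition~\ref{prop:counting} leaves at most $n^{-m/10}N^n$ candidates for $u$. A fixed candidate satisfies $Au\equiv0\pmod N$ with probability $\rho_N(u)^{n-k}\le(4/N)^{n-k}$. Hence
\[\mb{P}[\mc{E}_I]\le\sum_{N\in\mc{N}}n^{-m/10}N^n(4/N)^{n-k}\le n\cdot4^n2^{kn}n^{-m/10}\le16^{kn}n^{-m/10}.\qedhere\]
\end{proof}

\subsection{Inversion of randomness}\label{sub:inversion}
Fix $N\in\mc{N}$ and write $G=\mb{Z}/N\mb{Z}$. For $u\in G$, define an operator on functions on $G$ by
\[T_uF(z)=qF(z)+pF(z-u).\]
It fixes constants, preserves nonnegativity and the mean, and does not increase $\snorm{\cdot}_\infty$.

We need two lemmas about products of such operators. The first says that random averaging lowers the peaks of a function by the optimal factor $q$ at nearly every step, until they reach $n\snorm{F}_1$.

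\begin{lemma}\label{lem:averaging}
Let $m\le t\le n$, fix $F\colon G\to\mb{R}$, and let $v_1,\dots,v_t$ be independent and uniform in $G$. With probability at least $1-8^nn^{-m}$,
\[\snorm{T_{v_t}\cdots T_{v_1}F}_\infty\le n\snorm{F}_1+q^{t-m}\snorm{F}_\infty.\]
\end{lemma}

\begin{proof}
Since $|T_uF|\le T_u|F|$, we may assume that $F\ge0$. Put $\lambda=n\snorm{F}_1$, $F_0=F$ and $F_i=T_{v_i}F_{i-1}$. Each $F_i$ is nonnegative with mean $\snorm{F}_1$, so by Markov's inequality it exceeds $\lambda$ on at most a $1/n$ fraction of $G$.

A \emph{path} is a pair $(z_0,w)\in G\times\{0,1\}^t$. Given a path, define for $1\le i\le t$
\[z_i=z_{i-1}+w_iv_i,\qquad z_{i-1}'=z_{i-1}+(2w_i-1)v_i.\]
The points $z_{i-1},z_{i-1}'$ are $z_i,z_i-v_i$ in some order. Consequently,
\begin{equation}\label{eq:step}
F_i(z_i)=\alpha_iF_{i-1}(z_{i-1})+(1-\alpha_i)F_{i-1}(z_{i-1}')\quad\text{for some }\alpha_i\in\{p,q\}.
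\end{equation}
Call step $i$ of the path \emph{bad} if $F_{i-1}(z_{i-1}')>\lambda$, an event determined by $v_1,\dots,v_i$. For a fixed path, conditioning on $v_1,\dots,v_{i-1}$ fixes $F_{i-1}$ and $z_{i-1}$ and leaves $z_{i-1}'$ uniform in $G$. So step $i$ is bad with conditional probability at most $1/n$. The probability that some path has at least $m$ bad steps is therefore at most
\[N2^t\binom tm n^{-m}\le8^nn^{-m}.\]

Suppose that no path has $m$ or more bad steps, and let $z\in G$ satisfy $F_t(z)>\lambda$. Construct a path backwards from $z_t=z$, taking $z_{i-1}$ to be a point of $\{z_i,z_i-v_i\}$ at which $F_{i-1}$ is largest, and choosing $w_i$ accordingly. By \eqref{eq:step}, the excesses $d_i=F_i(z_i)-\lambda$ satisfy $d_0\ge d_1\ge\dots\ge d_t>0$. If step $i$ is not bad, then \eqref{eq:step} also gives $d_i\le\alpha_id_{i-1}\le qd_{i-1}$. Hence $F_t(z)-\lambda=d_t\le q^{t-m}d_0\le q^{t-m}\snorm{F}_\infty$.
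\end{proof}

The second lemma says that $m$ random odd shifts bring every function close to its mean in $L^2$.

\begin{lemma}\label{lem:gap}
Let $v_1,\dots,v_m$ be independent and uniform in $G$. With probability at least $1-4^nn^{-m/8}$, either some $v_j$ is even, or every $F\colon G\to\mb{R}$ satisfies
\[\snorm{T_{v_m}\cdots T_{v_1}F-\mb{E}F}_2\le n^{-3}\snorm{F}_2.\]
\end{lemma}

\begin{proof}
Put $\eta=n^{-1/4}\le1/2$. For $a\in G\setminus\{0\}$, the point $av_j/N$ is uniform on a finite subgroup of $\mb{R}/\mb{Z}$. A subgroup of order $d$ has at most $2\eta d$ nonzero points within distance $\eta$ of zero, so $\mb{P}[0<\snorm{av_j/N}_{\mb{T}}\le\eta]\le2\eta$. Thus, outside an event of probability at most
\[N2^m(2\eta)^{m/2}\le4^nn^{-m/8},\]
every $a\ne0$ has fewer than $m/2$ indices $j$ with $0<\snorm{av_j/N}_{\mb{T}}\le\eta$. Assume that this holds and that every $v_j$ is odd. Odd residues are invertible in $G$, so $av_j\ne0$ for all $j$ and all $a\ne0$. It follows that each $a\ne0$ has $\snorm{av_j/N}_{\mb{T}}>\eta$ for at least $m/2$ indices $j$.

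The character $z\mapsto e^{2\pi iaz/N}$ is an eigenfunction of $T_u$ with eigenvalue $q+pe^{-2\pi iau/N}$. Moreover,
\[|q+pe^{-2\pi i\theta}|^2=1-4pq\sin^2(\pi\theta)\le\exp(-8p\snorm{\theta}_{\mb{T}}^2),\]
since $|\sin(\pi\theta)|\ge2\snorm{\theta}_{\mb{T}}$ and $q\ge1/2$. Hence the eigenvalue of $T_{v_m}\cdots T_{v_1}$ on each nonconstant character has modulus at most $\exp(-2p\eta^2m)=\exp(-2pm/\sqrt n)\le n^{-3}$. Parseval's identity completes the proof.
\end{proof}

We now apply Lemma~\ref{lem:averaging} twice, with Lemma~\ref{lem:gap} in between.

\begin{proof}[Proof of Proposition~\ref{prop:counting}]
Let $v$ be uniform in $G^n$. Split its coordinates into three consecutive blocks of lengths $n-3m$, $m$ and $2m$, and let $\mc{O}$ be the event that all coordinates in the middle block are odd. Both $\rho_N$ and the law of $v$ are invariant under permutations of the coordinates, so
\begin{equation}\label{eq:symmetry}
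\mb{P}[v\text{ is incompressible and }\rho_N(v)>2/N]\le\binom nm\,\mb{P}[\mc{O}\text{ and }\rho_N(v)>2/N].
\end{equation}
Let $f_0=N\mathbf{1}_{\{0\}}$ and $f_i=T_{v_i}f_{i-1}$. Then $f_i(z)=N\,\mb{P}_b[b_1v_1+\dots+b_iv_i=z]$. In particular, $f_i\ge0$, $\mb{E}f_i=1$ and $f_n(0)=N\rho_N(v)$. We expose the blocks in order.

\medskip
\noindent\textbf{First block.} Apply Lemma~\ref{lem:averaging} to $f_0$ with $t=n-3m\ge m$. Since $N\le q^{-(n-4m)}$, outside an event of probability at most $8^nn^{-m}$ we have
\[\snorm{f_{n-3m}}_\infty\le n+q^{n-4m}N\le2n.\]

\medskip
\noindent\textbf{Second block.} Put $F=f_{n-2m}-1$. Then $\snorm{F}_\infty\le2n$, because $0\le f_{n-2m}\le2n$. By Lemma~\ref{lem:gap}, outside a further event of probability at most $4^nn^{-m/8}$, the event $\mc{O}$ implies
\[\snorm{F}_1\le\snorm{F}_2\le n^{-3}\snorm{f_{n-3m}}_2\le2n^{-2}.\]

\medskip
\noindent\textbf{Third block.} Condition on the first two blocks, which fixes $F$. The last block transforms $F$ into $f_n-1$. By Lemma~\ref{lem:averaging} with $t=2m$, outside a further event of probability at most $8^nn^{-m}$, the event $\mc{O}$ implies
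\[\snorm{f_n-1}_\infty\le n\snorm{F}_1+q^m\snorm{F}_\infty\le2/n+2nq^m\le1,\]
and hence $\rho_N(v)\le2/N$.

\medskip
Adding the three exceptional probabilities, we see that the right side of \eqref{eq:symmetry} is at most $3\cdot16^nn^{-m/8}$. Since $m=\lfloor\delta n\rfloor$, this is at most $n^{-m/10}$ for large $n$.
\end{proof}

\end{document}
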